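\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\loc}{\mathrm{loc}}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\HH{\mathbb H}
\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cF{\mathcal F}\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cS{\mathcal S}
\def\ex{\mathfrak e}\def\sj{\mathsf j}\def\sQ{\mathsf Q}\def\bP{\mathbf P}
\def\la{\langle}\def\ra{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[The GP equation below the scaling exponent]
{Conserved energies and global flow for the one dimensional Gross-Pitaevskii equation below the scaling exponent}
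\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Koch and Liao proved that the one dimensional Gross-Pitaevskii equation is globally well-posed in spaces $X^s$, $s\ge0$, of functions modulo a constant phase. We continue this scale, with its conserved energies and its global flow, to $s\ge-1$, half a derivative below the scaling exponent. The elements of the new spaces are causal curves in Minkowski space. The conserved energies are equivalent to explicit energy norms, with absolute constants and for data of any size. The flow extends further to a nonlinear version of $H^{-1}+\la x\ra L^2$, in which no boundary condition is imposed. An example shows that neither the regularity nor the weight can be lowered.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the Cauchy problem for the Gross-Pitaevskii equation on the real line,
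\begin{equation}\label{GP}
iq_t+q_{xx}=2q(|q|^2-1),\qquad q:\R\times\R\to\C .
\end{equation}
Up to a time dependent phase this is the defocusing cubic nonlinear Schr\"odinger equation (NLS). Finiteness of its Hamiltonian $\int|q_x|^2+(|q|^2-1)^2\,dx$ forces $|q|\to1$ at infinity.

Global well-posedness at finite energy goes back to Zhidkov \cite{Zh}; see also G\'erard \cite{Ge}. Koch and Liao introduced the spaces
\[
X^s=\{q\in H^s_\loc:\ |q|^2-1,\ q_x\in H^{s-1}\}/\mathbb S^1,\qquad s\ge0,
\]
with the distance
\begin{equation}\label{ds}
d^s(p,q)^2=\int_\R\inf_{|c|=1}\|\sech(\cdot-y)(cp-q)\|_{H^s}^2\,dy .
\end{equation}
They constructed conserved energies and a global flow for $s>\frac12$ in \cite{KL1} and for $s\ge0$ in \cite{KL2}. To our knowledge this is still the best range in the literature. Liao and Wegner \cite{LW} have used these energies for the higher flows.

For decaying solutions of NLS, conserved energies \cite{KT,KVZ} and global well-posedness \cite{HKV} are known in $H^s$ above the scaling exponent $s=-\frac12$. At and below this exponent there is norm inflation, see \cite{HKV} and the references there. Bessonov and Denisov \cite{BD2} bounded the $H^s$ norms, $-1\le s\le0$, of solutions with data in $L^2$. Without decay, global flows were recently constructed by Klaus \cite{Kl} and by Kotani, Wang, Xu and Zhang \cite{KWXZ}, in modulation spaces of bounded continuous functions.

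We show that the theory of \cite{KL2} passes through the scaling exponent, provided that regularity is measured in a nonlinear way, and that it ends at $s=-1$. The spaces are defined in Subsection \ref{subs:spaces}. The main result, Theorem \ref{thm:GP}, is stated in Subsection \ref{subs:results}, and Subsection \ref{subs:ideas} explains the proofs.

\subsection{The spaces \texorpdfstring{$X^s$ and $W$}{Xs and W}}\label{subs:spaces}
We equip $\R^{1,2}=\R\times\C$ with the form $\la X,Y\ra=X_0Y_0-\Re(X_\perp\overline{Y_\perp})$. A vector is \emph{causal} if $X_0\ge|X_\perp|$, and then we write $|X|=\la X,X\ra^{1/2}$. Causal vectors satisfy $\la X,Y\ra\ge|X||Y|$. Those of length one form the hyperbolic plane $\HH$, with base point $o=(1,0)$ and distance given by $\cosh d(X,Y)=\la X,Y\ra$. For a curve $R$ in $\HH$, $|\dot R|$ is its hyperbolic speed. Let
\[
\sj=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
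\sQ(q)=\begin{pmatrix}0&q\\\bar q&0\end{pmatrix},\qquad
H(X)=X_0\,\mathrm{Id}+\sQ(X_\perp).
\]
The group $SU(1,1)$ acts by Lorentz transformations through $H\mapsto g^*Hg$.

The \emph{spin field} $S:\R\to\HH$ of a potential $q\in L^1_\loc$ is defined by
\begin{equation}\label{frame}
G_x=\sQ(q)G,\qquad G(0)\in SU(1,1),\qquad H(S)=G^*G .
\end{equation}
Its velocity in a parallel frame is $2q$. So $q$ modulo $\mathbb S^1$ carries the same information as $S$ modulo $SU(1,1)$. This is the classical correspondence of Hasimoto \cite{Ha} and Zakharov--Takhtajan \cite{ZT}. The curve $\Gamma[q]=\int S\,dx$ is timelike with proper time $x$, and we identify it with $q$.

\begin{defi}
A \emph{filament} is a Lipschitz curve $\sigma\mapsto\Gamma(\sigma)\in\R^{1,2}$ with $\dot\Gamma$ causal and $\dot\Gamma_0=1$, together with a primitive $x(\sigma)$ of $|\dot\Gamma|$ which maps $\R$ onto $\R$. We identify filaments which differ by a translation of $\R^{1,2}$, an element of $SU(1,1)$ and a change of parameter. We say that $\Gamma_n\to\Gamma$ \emph{locally} if $(\Gamma_n,x_n)\to(\Gamma,x)$ locally uniformly for suitable representatives.
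\end{defi}

In that case the unit vectors $(\dot\Gamma_{n\perp},\dot x_n)$ converge in $L^2_\loc$. Local convergence is metrizable. Indeed, for a fixed bump function $\chi\ge0$ the conditions $\Gamma_0=\sigma$, $\int\chi(x)\Gamma\dot x=0$ and $\int\chi(x)\dot\Gamma_\perp=0$ select a representative, continuously and uniquely up to rotation.

Integrals along a filament are taken in $d\sigma$. They do not depend on the parametrization, and on $\Gamma[q]$ we use $x$ as the parameter. We write $\tau(J)=\int_J\dot x$ for the proper time of a compact parameter interval $J$, and
\[
\ex(P)=\la P,\dot\Gamma\ra-\dot x\ge0\qquad(P\in\HH)
\]
for the \emph{excess}. On $\Gamma[q]$ it equals $\cosh d(P,S)-1$. Sums over $\kappa$ run over the dyadic numbers $1,2,4,\dots$, and $K$ is always dyadic.

The spin fields of constants of modulus $B$ are the geodesics $\gamma$ of speed $2B$. We compare a filament with them on the scale $1/\kappa$ by setting
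\begin{align*}
\beta_\kappa(J)&=\kappa\inf_{\gamma:\ 0\le B\le2\kappa}\int_J\ex(\gamma(x))+\kappa^{-4}(B^2-1)^2\dot x,\\
\cB_\kappa(\Gamma;\Omega)&=\kappa^{-1}\sup\sum_i\log\bigl(1+\beta_\kappa(J_i)\bigr).
\end{align*}
The supremum is over finite families of non-overlapping intervals $J_i\subset x^{-1}(\Omega)$ with $\tau(J_i)\le2/\kappa$. We omit $\Omega$ if $\Omega=\R$. The quantity $\cB_\kappa$ is a substitute for $\|(\kappa^2-\partial_x^2)^{-1}(q_x,|q|^2-1)\|_{L^2}^2$. The energy norms are
\[
E^{-1}(\Gamma)^2=\cB_1(\Gamma),\qquad
E^s(\Gamma)^2=\sum_\kappa\kappa^{2s+2}\cB_\kappa(\Gamma)\quad(-1<s<0).
\]
For $-1\le s<0$ we let $X^s$ be the set of filaments with $E^s<\infty$. As in the Kolmogorov--Riesz criterion, $\Gamma_n\to\Gamma$ in $X^s$ means local convergence together with
\[
\lim_{L\to\infty}\limsup_{n}\cB_1(\Gamma_n;|x|>L)=0
\]
and, if $s>-1$, $\lim_{K\to\infty}\limsup_n\sum_{\kappa>K}\kappa^{2s+2}\cB_\kappa(\Gamma_n)=0$.

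We also use a larger space without a boundary condition. Let
\begin{equation}\label{FK}
\cF_K(\Gamma;\Omega)=\inf_R\int_{x\in\Omega}\ex(R)+\Bigl(\dot x^2+\frac{|\dot R|^2}{K^2+x^2}\Bigr)^{1/2}-\dot x,
\end{equation}
where $R$ runs over locally absolutely continuous curves in $\HH$. We let $W$ be the set of filaments with $\cF_1<\infty$. Convergence in $W$ means local convergence together with $\lim_K\limsup_n\cF_K(\Gamma_n)=0$. Continuity is always meant sequentially.

The choice $R=S$ shows that $W$ contains every $q$ with $\int|q|^2/(1+x^2)\,dx<\infty$, for instance all bounded functions. It also contains every measurable spin field $\tilde S$ with $\int(\cosh d(\tilde S,S)-1)\,dx<\infty$, where $S$ belongs to such a $q$.

\begin{thm}[Properties of the spaces]\label{thm:spaces}\
\begin{enumerate}[(i)]
\item For $-\frac12<s<0$ the map $q\mapsto\Gamma[q]$ extends to a continuous injection of $\{q\in H^s_\loc:d^s(1,q)<\infty\}/\mathbb S^1$, with the distance \eqref{ds}, into $X^s$.
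\item The inclusions $X^0\subset X^s\subset X^{-1}\subset W$, $-1<s<0$, are continuous. The set $1+C_c^\infty$ is dense in $X^{-1}$, and $C_c^\infty$ is dense in $W$.
\item Let $-1\le s<0$, $V\in L^\infty\cap H^{s+1}$ and $G=e^{x\sQ(1)}$. The spin field given by $H(S)=G^*e^{2\sQ(V)}G$ belongs to $X^s$.
\end{enumerate}
\end{thm}

For real $V$ the potential in (iii) is $1+V_x$. Thus for $s<-\frac12$ the space $X^s$ contains potentials with Dirac masses or with a localized white noise.

\subsection{Energies and the global flow}\label{subs:results}
We first recall the main theorem of \cite{KL2}. It uses the rescaled norms $E^s_\tau(q)=\|(\tau^2-\partial_x^2)^{(s-1)/2}(q_x,|q|^2-1)\|_{L^2}$.

\begin{thm}[Koch--Liao]\label{thm:KL}
For $s\ge0$ equation \eqref{GP} has a continuous global flow on $X^s$. There are conserved energies $\cE^s_\tau$, $\tau\ge2$, which are equivalent to $(E^s_\tau)^2$ when $\tau^{-1/2}E^0_\tau$ is small.
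\end{thm}

Our main result is the following.

\begin{thm}[Global flow and conserved energies for $s\ge-1$]\label{thm:GP}
The flow of \eqref{GP} on $X^0$ extends uniquely to a continuous map $\Phi:\R\times X^{-1}\to X^{-1}$, and $(\Phi_t)$ is a group. For every $s\in[-1,0)$:
\begin{itemize}
\item $\Phi$ restricts to a continuous map $\R\times X^s\to X^s$.
\item There is a continuous conserved energy $\cE^s:X^s\to[0,\infty)$ with
\[
C^{-1}E^s(\Gamma)^2\le\cE^s(\Gamma)\le CE^s(\Gamma)^2\qquad\text{for all }\Gamma\in X^s,
\]
where $C$ is an absolute constant.
\end{itemize}
In particular $E^s(\Phi_t\Gamma)\le CE^s(\Gamma)$ for all $t\in\R$.
\end{thm}

It follows from two more precise statements. Equation \eqref{GP} is the compatibility condition of
\begin{equation}\label{Lax}
u_x=\begin{pmatrix}-i\lambda&q\\\bar q&i\lambda\end{pmatrix}u,\qquad
u_t=2\lambda u_x+i\begin{pmatrix}1-|q|^2&q_x\\-\bar q_x&|q|^2-1\end{pmatrix}u .
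\end{equation}
Let $q\in1+\cS$, $\Im\lambda>0$ and $z=\sqrt{\lambda^2-1}$ with $\Im z>0$. The Jost solution $u$ is asymptotic to $e^{-izx}(1,i(\lambda-z))^T$ at $-\infty$, and to $T^{-1}(\lambda)$ times this expression at $+\infty$. The class $1+\cS$ and the transmission coefficient $T^{-1}$ are preserved by the flow \cite{FT,KL2}. Put $\omega_\kappa=\sqrt{1+\kappa^2}$.

\begin{thm}[Energies at one scale]\label{thm:energies}
For dyadic $\kappa$ there are functionals $\cK_\kappa$ on the set of all filaments, with values in $[0,\infty]$, such that the following holds.
\begin{enumerate}[(i)]
\item $3\kappa^2\cK_\kappa=\omega_{2\kappa}\log|T^{-1}(2i\kappa)|-\omega_\kappa\log|T^{-1}(i\kappa)|$ on $1+\cS$.
\item $C^{-1}\cB_\kappa\le\cK_\kappa\le C\cB_\kappa$ with an absolute constant $C$.
\item $\cK_\kappa$ is lower semicontinuous under local convergence. It is finite and continuous on $X^{-1}$.
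\item Let $\cE^{-1}=\cK_1$ and $\cE^s=\sum_\kappa\kappa^{2s+2}\cK_\kappa$ for $-1<s<0$. A sequence in $X^s$ converges to $\Gamma\in X^s$ if and only if it converges locally and $\cE^s(\Gamma_n)\to\cE^s(\Gamma)$.
\end{enumerate}
\end{thm}

In the notation of \cite{KL2}, (i) reads $6\kappa^2\cK_\kappa=\cE^0_{2\omega_\kappa}-\cE^0_{2\omega_{2\kappa}}$. So (ii) also gives the size of these energies for large data.

\begin{thm}[The flow without a boundary condition]\label{thm:W}
The flow of \eqref{GP} on $\cS$ extends uniquely to a continuous map $\Phi:\R\times W\to W$. It is a group, and on $X^0$ it is the flow of Theorem \ref{thm:KL}. For $|t|\le\frac1{20}$,
\begin{equation}\label{Wbound}
\cF_K(\Phi_t\Gamma)\le C\Bigl(\cF_K(\Gamma)+\frac{\log K}K\Bigr),\qquad K\ge K_0,
\end{equation}
where $C$ is absolute and $K_0$ depends only on an upper bound for $\cF_1(\Gamma)$.
\end{thm}

Below $s=-1$, or with a weaker weight than $(1+x^2)^{-1}$, even the weakest form of continuity fails.

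\begin{thm}[Optimality]\label{thm:sharp}
Let $1\ne q\in1+C_c^\infty$ and $0<t\le\frac1{20}$. Let $0\neq\chi\in C_c^\infty((-2,-1))$ be real, and put
\[
L=N/\log N,\qquad V_N=L^{-1/2}\chi(x/L)\cos Nx,\qquad q_N=q+\partial_xV_N .
\]
As $N\to\infty$, $q_N-q\to0$ in $H^s$ and in $L^2((1+x^2)^sdx)$ for every $s<-1$. The $q_N$ are bounded in $X^{-1}$, and their spin fields satisfy $d(S_N,S)=2|V_N|\to0$ uniformly. However, no subsequence of the spin fields of $q_N(t)$ converges to that of $q(t)$ in the sense of distributions, whatever representatives are chosen.
\end{thm}

\begin{rmk}
As in \cite{HKV}, rough solutions are limits of smooth ones. They also have an intrinsic description by the Lax pair (Definition \ref{def:arrow}). We do not claim that they solve \eqref{GP} in distributions. We make no claim about the linear spaces $1+H^s$, $s\le-\frac12$, or about analyticity of $\cE^s$.
\end{rmk}

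\subsection{Ideas of the proofs}\label{subs:ideas}

\subsubsection{Proof of Theorem \ref{thm:GP} from Theorems \ref{thm:spaces}, \ref{thm:energies} and \ref{thm:W}}
Let $\Gamma\in X^{-1}$, and let $q_n\in1+C_c^\infty$ converge to $\Gamma$ in $X^{-1}$, hence in $W$. Then $q_n(t)\to\Phi_t\Gamma$ locally, and
\[
\cK_\kappa(\Phi_t\Gamma)\le\liminf_n\cK_\kappa(q_n(t))=\lim_n\cK_\kappa(q_n)=\cK_\kappa(\Gamma).
\]
So $\Phi_t\Gamma\in X^{-1}$, and the same inequality for $\Phi_{-t}$ gives equality. Hence every $\cE^s$ is conserved and every $X^s$ is invariant. If $\Gamma_n\to\Gamma$ in $X^s$ and $t_n\to t$, then $\Phi_{t_n}\Gamma_n\to\Phi_t\Gamma$ locally and the energies converge. By Theorem \ref{thm:energies}(iv) this is convergence in $X^s$. The equivalence with $(E^s)^2$ is Theorem \ref{thm:energies}(ii), and uniqueness follows from density. \qed

\subsubsection{Idea of the proof of Theorem \ref{thm:energies}}
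In the frame $G$ the spectral problem is a canonical system, which makes sense for every filament. Its Weyl solution at $i\kappa$ defines a point $P_\kappa\in\HH$ which pursues the spin field. The pair $(P_\kappa,P_{2\kappa})$ determines a moving geodesic, and $\cK_\kappa$ is the integral of a nonnegative density which compares the filament with this geodesic.

The use of canonical systems, and of the local oscillation of $G^*G$, is due to Bessonov and Denisov \cite{BD1,BD2} in the case of zero background. Their two-sided bounds lose an exponential. The positivity of our density is a pointwise form of an inequality of Deift--Simon type \cite{DS}. Partitions like the one we use for large oscillations occur in growth estimates for canonical systems \cite{Ro2,LRW}.

\subsubsection{Idea of the proofs of Theorems \ref{thm:W} and \ref{thm:sharp}}
The propagator of \eqref{Lax} is an entire matrix function which maps Weyl solutions to Weyl solutions. This view of integrable flows is that of Remling's Toda maps \cite{Re2}; it is also close to \cite{KWXZ}. We split any such matrix into two entire parts, one for each Weyl solution, up to Cauchy integrals of controlled size.

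The splitting has two consequences. The growth of the propagator in $\lambda$ determines the solution, which gives uniqueness. Moreover the spectral mass at frequency $\xi$ moves with speed $O(|\xi|)$, up to logarithmic errors, which gives compactness. Mass which passes by at infinite frequency translates the solution, and this is what happens in Theorem \ref{thm:sharp}.

\subsection*{Organisation of the paper}
Theorems \ref{thm:energies} and \ref{thm:spaces} are proved in Section \ref{sec:energies}, and Theorems \ref{thm:W} and \ref{thm:sharp} in Section \ref{sec:flow}.

\section{The energies and the topology of \texorpdfstring{$X^s$}{Xs}}\label{sec:energies}

We use three elementary inequalities for $P,P'\in\HH$, which are checked by taking $P=o$:
\begin{gather}
\la P',\dot\Gamma\ra\le e^{d(P,P')}\la P,\dot\Gamma\ra,\label{el1}\\
\|\dot\Gamma-\dot xP\|\lesssim\ex(P)+\sqrt{\ex(P)\dot x}\quad\text{for $P$ in a fixed bounded set},\label{el2}\\
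\ex(P')\lesssim\ex(P)+d(P,P')^2\dot x\quad\text{if }d(P,P')\le1 .\label{el3}
\end{gather}
The norm in \eqref{el2} is the Euclidean one.

\subsection{The Lax operator of a filament}
The substitution $u=G\psi$ turns the first equation in \eqref{Lax} into
\begin{equation}\label{can}
\dot\psi=-i\lambda\,\sj H\psi,\qquad H=H(\dot\Gamma)\ge0,\qquad\sqrt{\det H}=\dot x .
\end{equation}
After a constant unitary change of basis this is a real canonical system with constant trace. We quote the following classical facts \cite{dB,Re1,Ro1}.

\begin{enumerate}[(C1)]
\item For $\lambda\notin\R$ there are solutions $\psi_\pm\neq0$, unique up to factors, with $\psi_\pm^*H\psi_\pm$ integrable near $\pm\infty$. Their values span the \emph{Weyl lines} $\cL_\pm(\sigma,\lambda)$. On the upper half plane $\C_+$ we have $\cL_-=\C(1,w)^T$ and $\cL_+=\C(\tilde w,1)^T$, where $w,\tilde w$ are holomorphic with values in the open unit disc. Moreover
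\[
\psi_-(\sigma,\lambda')^*\sj\,\psi_-(\sigma,\lambda)=-i(\lambda-\overline{\lambda'})\int_{-\infty}^\sigma\psi_-(\lambda')^*H\psi_-(\lambda).
\]
\item If $\Gamma_n\to\Gamma$ locally uniformly, then $w,\tilde w$ converge locally uniformly in $(\sigma,\lambda)$. Convergence of $x_n$ is not needed for this.
\item (de Branges) The functions $w(\sigma,\cdot)$ and $\tilde w(\sigma,\cdot)$ determine $\dot\Gamma(\sigma+\cdot)$.
\item (Krein--de Branges) The transfer matrix of \eqref{can} across $J$ is in the Cartwright class and has exponential type $\tau(J)$. Hence its norm is at most $C_\varepsilon\exp(\tau(J)|\Im\lambda|+\varepsilon|\lambda|)$ for every $\varepsilon>0$ \cite{Le}.
\end{enumerate}

Write $[\psi]=\psi^*\sj\psi$. For $\lambda\in\C_+$ define $P(\sigma,\lambda)\in\HH$ and $p(\sigma,\lambda)\ge1$ by
\[
\la P,X\ra=\frac{\psi_-^*H(X)\psi_-}{[\psi_-]},\qquad
p=\la P,o\ra=\frac{|\psi_-|^2}{[\psi_-]}=\frac{1+|w|^2}{1-|w|^2}.
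\]
For $\kappa>0$ we abbreviate
\[
P_\kappa=P(\cdot,i\kappa),\qquad\ell_\kappa=\kappa\la P_\kappa,\dot\Gamma\ra,\qquad\delta_\kappa=\ex(P_\kappa).
\]
The Schwarz--Pick lemma gives
\begin{equation}\label{SP}
d(P_\kappa,P_{\kappa'})\le|\log(\kappa/\kappa')|,\qquad
p(\lambda)\le p(i\kappa)\frac{\kappa^2+|\lambda|^2}{\kappa\Im\lambda}.
\end{equation}
From \eqref{can} and $H(X)\sj H(Y)+H(Y)\sj H(X)=2\la X,Y\ra\sj$ we obtain
\begin{equation}\label{pursuit}
\frac d{d\sigma}\log[\psi_-]=2\Im\lambda\,\la P,\dot\Gamma\ra,\qquad
\dot P_\kappa=2\kappa\bigl(\dot\Gamma-\la P_\kappa,\dot\Gamma\ra P_\kappa\bigr).
\end{equation}
In particular $|\dot P_\kappa|^2=4(\ell_\kappa^2-\kappa^2\dot x^2)$.

\begin{lem}\label{lem:pursuit}
Let $R$ be a locally absolutely continuous curve in $\HH$, and put $\Lambda=\ex(R)+(\dot x^2+\kappa^{-2}|\dot R|^2)^{1/2}-\dot x$. If $\sigma'<\sigma\le\sigma''$ and $x(\sigma)-x(\sigma')=1/\kappa$, then
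\[
\frac1\kappa d(P_\kappa,R)(\sigma)+\int_\sigma^{\sigma''}\delta_\kappa\lesssim\frac1\kappa+\int_{\sigma'}^{\sigma''}\Lambda .
\]
\end{lem}

\begin{proof}
Let $c=\la P_\kappa,R\ra$, $v=\log(1+c)$ and $\vartheta=\tanh\frac12d(P_\kappa,R)<1$. By \eqref{pursuit},
\begin{align*}
\dot v&=\frac{2\kappa(\ex(R)-c\delta_\kappa-(c-1)\dot x)+\la P_\kappa,\dot R\ra}{1+c}\\
&\le\kappa\ex(R)-\kappa\delta_\kappa+\vartheta|\dot R|-2\kappa\vartheta^2\dot x\le C\kappa\Lambda-\kappa\delta_\kappa .
\end{align*}
Also $\delta_\kappa+\ex(R)+2\dot x=\la P_\kappa+R,\dot\Gamma\ra\ge e^{v/2}\dot x$. So, with a larger $C$, the function $\tilde v=v-\kappa\int_{\sigma'}(C\Lambda+2\dot x)$ satisfies $\frac d{d\sigma}e^{-\tilde v/2}\ge\frac\kappa2\dot x$. Thus $\tilde v(\sigma)\le2\log2$, which bounds the first term. Integrating the inequality for $\dot v$ over $[\sigma,\sigma'']$ bounds the second.
\end{proof}

Here and in \eqref{FK} we may allow isolated jumps of $R$, since they are limits of fast motions. A jump of length $r$ costs $r/\kappa$ in the lemma and $r/\sqrt{K^2+x^2}$ in \eqref{FK}.

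\subsection{The conserved density}
Let $Y=2P_{2\kappa}-P_\kappa$ and $c=\la P_\kappa,P_{2\kappa}\ra$. We claim that $c<\frac54$. With $\psi=\psi_-(i\kappa)$ and $\tilde\psi=\psi_-(2i\kappa)$, (C1) and the Cauchy--Schwarz inequality give
\[
\frac{1+c}2=\frac{|\psi^*\sj\tilde\psi|^2}{[\psi][\tilde\psi]}\le\frac98 .
\]
In the case of equality, $\psi$ is a fixed multiple of $\tilde\psi$ on a set of positive measure where $\det H>0$. Differentiating on this set contradicts \eqref{can}.

Hence $Y$ is causal and $y=|Y|=\sqrt{5-4c}\in(0,1]$. We define
\begin{gather*}
U=Y/y,\qquad y_*=(\omega_{2\kappa}-\omega_\kappa)/\kappa,\qquad\theta=\log(y/y_*),\\
k_\kappa=\cosh\theta\,\la U,\dot\Gamma\ra-\dot x=\cosh\theta\,\ex(U)+(\cosh\theta-1)\dot x,\qquad\cK_\kappa=\int_\R k_\kappa .
\end{gather*}

\begin{lem}\label{lem:density}
Along every filament,
\begin{gather}
\dot y=3\kappa\la U,\dot\Gamma\ra-y(\ell_\kappa+\ell_{2\kappa}),\label{ydot}\\
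3\kappa^2k_\kappa=\omega_{2\kappa}(\ell_{2\kappa}-\omega_{2\kappa}\dot x)-\omega_\kappa(\ell_\kappa-\omega_\kappa\dot x)+\tfrac12\kappa y_*\dot\theta .\label{density}
\end{gather}
\end{lem}

\begin{proof}
With $Z=2P_{2\kappa}+P_\kappa$, \eqref{pursuit} gives $\dot Y=\kappa(6\dot\Gamma-\la Y,\dot\Gamma\ra Z-\la Z,\dot\Gamma\ra Y)$. Since $\la Y,Z\ra=3$, we get \eqref{ydot}. Therefore
\[
\ell_{2\kappa}-\ell_\kappa=\kappa y\la U,\dot\Gamma\ra,\qquad
\ell_{2\kappa}+\ell_\kappa=3\kappa y^{-1}\la U,\dot\Gamma\ra-\dot\theta .
\]
Multiply the first identity by $\frac12(\omega_{2\kappa}+\omega_\kappa)=3\kappa/(2y_*)$ and the second by $\frac12(\omega_{2\kappa}-\omega_\kappa)=\kappa y_*/2$. Their sum is \eqref{density}, because $\omega_{2\kappa}^2-\omega_\kappa^2=3\kappa^2$.
\end{proof}

If the spin field is a geodesic $\gamma$ of speed $2B$, then
\begin{equation}\label{geo}
\kappa P_\kappa=\sqrt{\kappa^2+B^2}\,\gamma-\tfrac12\gamma_x,\qquad U=\gamma,\qquad\kappa y=\sqrt{4\kappa^2+B^2}-\sqrt{\kappa^2+B^2}.
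\end{equation}
We denote this pair $(P_\kappa,P_{2\kappa})$ by $\bP^\gamma(x)$. As $B$ runs over $[0,\infty)$, $y$ runs over $(0,1]$. By homogeneity of $\HH$, every pair of points with $c<\frac54$ is therefore equal to $\bP^\gamma(x_0)$ for some $\gamma$, where $x_0$ can be prescribed.

\subsection{Proof of Theorem \ref{thm:energies}}
For $q\in1+\cS$ the asymptotics of the Jost solution and \eqref{pursuit} give $\int(\ell_\kappa-\omega_\kappa)\,dx=\log|T^{-1}(i\kappa)|$, and $\theta\to0$ at $\pm\infty$. So (i) follows from \eqref{density}.

In Steps 1--3 we replace $(\Gamma,x)$ by $(\kappa\Gamma,\kappa x)$. Then the scale is $1$ and the background has modulus $A=1/\kappa\le1$. This means that $\omega_j=\sqrt{j^2+A^2}$ for $j=1,2$, that $y_*\in[\frac45,1]$, and that
\[
\beta(J)=\inf_{B\le2}\int_J\ex(\gamma)+(B^2-A^2)^2\dot x .
\]
We drop the index $\kappa$ and write $\bP=(P_1,P_2)$. By \eqref{geo}, $|\theta(\bP^\gamma)|\sim|B^2-A^2|$ for $B\le2$. No constant depends on $A$.

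\smallbreak\noindent\textbf{Step 1. Lower bound.} We show that
\begin{equation}\label{lower}
\log(1+\beta(J))\lesssim m:=\int_Jk\qquad\text{if }\tau=\tau(J)\le2 .
\end{equation}
Fix a small absolute constant $c_0$. Since $\la U,P_j\ra\lesssim1/y\lesssim\cosh\theta$, \eqref{el1} gives $|\dot P_j|\le2\ell_j\lesssim k+\dot x$. If $m\ge c_0\tau$, we take for $\gamma$ a constant value of $P_1$ on $J$. Then $\beta(J)\le Cme^{Cm}$ by \eqref{el1}, and \eqref{lower} follows.

If $m<c_0\tau$, there is $\sigma_0\in J$ with $\theta(\sigma_0)^2\le2m/\tau$. Choose $\gamma$ with $\bP^\gamma(x(\sigma_0))=\bP(\sigma_0)$. Then $B\le2$ and $\tau(B^2-A^2)^2\lesssim m$. We may assume $U(\sigma_0)=o$. Both $\bP$ and $\bP^\gamma\circ x$ solve
\[
\dot P_j=2j\bigl(U(\bP)-\la P_j,U(\bP)\ra P_j\bigr)\dot x+\text{error}.
\]
The error vanishes for $\bP^\gamma\circ x$. For $\bP$ it is $O(k+\sqrt{k\dot x})$ by \eqref{el2}, as long as $\bP$ stays in a fixed small neighbourhood of $\bP^\gamma\circ x$. There $U$ is a smooth function of the pair. Gronwall's lemma and a continuity argument give $d(\bP,\bP^\gamma)\lesssim\sqrt m$ on $J$, and hence $d(U,\gamma)\lesssim\sqrt m$. Now \eqref{el3} yields $\beta(J)\lesssim m$.

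\smallbreak\noindent\textbf{Step 2. A rough upper bound.} For $n\in\Z$ fix $\sigma_n$ with $x(\sigma_n)=n$, and let
\[
m_n=\int_{\sigma_n}^{\sigma_{n+1}}k,\qquad\varepsilon_n=\cB(\Gamma;[n-3,n+1]),\qquad\text{so that }\sum_n\varepsilon_n\le5\cB(\Gamma).
\]
We claim that $m_n\lesssim1+\varepsilon_n$.

Starting from $\sigma_{n+1}$ and moving left, cover $[\sigma_{n-2},\sigma_{n+1}]$ by adjacent intervals $I_i$ whose chords $b_i=\int_{I_i}\dot\Gamma$ have length one. Each has parameter length at least one and proper time at most one. So there are finitely many, at least three, and they lie in $x^{-1}([n-3,n+1])$.

For $J=I_i\cup I_{i+1}$, \eqref{el1} gives $2\le|b_i+b_{i+1}|\le e^8(\tau(J)+\beta(J))$. Therefore
\[
1+d(b_i,b_{i+1})\lesssim\log|b_i+b_{i+1}|\lesssim\tau(J)+\log(1+\beta(J)).
\]
Summing separately over even and odd $i$, we see that the sum of the left sides is $O(1+\varepsilon_n)$. Lemma \ref{lem:pursuit} with $R=b_i$ on $I_i$ then gives
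\[
\int_{\sigma_{n-1}}^{\sigma_{n+1}}(\ell_1+\ell_2)\lesssim1+\varepsilon_n .
\]
By \eqref{ydot}, $\dot y\ge3\dot x-y(\ell_1+\ell_2)$. So $-\theta(\sigma_n)\le\int_{\sigma_{n-1}}^{\sigma_n}(\ell_1+\ell_2)$, while $\theta\le1$ everywhere. The claim follows by integrating \eqref{density}.

\smallbreak\noindent\textbf{Step 3. Upper bound.} We show that
\begin{equation}\label{upper}
m_n\lesssim\sum_{l\le n}e^{-2(n-l)}\varepsilon_l .
\end{equation}
If $\varepsilon_n>1$, put $r_n=0$. Otherwise let $\gamma_n$ be a minimizer for $\beta([\sigma_{n-1},\sigma_{n+1}])\le2\varepsilon_n$, and put
\[
r(\sigma)=\sum_{j=1}^2d\bigl(P_j(\sigma),P_j^{\gamma_n}(x(\sigma))\bigr),\qquad r_n=r(\sigma_n).
\]
Lemma \ref{lem:pursuit} with $R=\gamma_n\circ x$ shows that $r_n\lesssim1$.

The distance $d$ between two solutions $P,\tilde P$ of the equation for $P_j$ in \eqref{pursuit} satisfies
\[
\dot d=-2j\la P+\tilde P,\dot\Gamma\ra\tanh(d/2)\le-2d\,\dot x .
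\]
By \eqref{el2}, $P_j^{\gamma_n}\circ x$ solves that equation on $[\sigma_n,\sigma_{n+1}]$ up to an error which is $O(\sqrt{\varepsilon_n})$ in $L^1$. Hence on this interval
\begin{equation}\label{rbound}
r(\sigma)\le e^{-2(x(\sigma)-n)}r_n+C\sqrt{\varepsilon_n}.
\end{equation}

If also $\varepsilon_{n+1}\le1$, then $\int_n^{n+1}d(\gamma_n,\gamma_{n+1})^2dx\lesssim\varepsilon_n+\varepsilon_{n+1}$, because $\ex(P)+\ex(P')\ge(|P+P'|-2)\dot x$. So the two geodesics are $O(\sqrt{\varepsilon_n+\varepsilon_{n+1}})$ close at two values of $x$ which are $\frac13$ apart. As their speeds are bounded, they are equally close in $C^1([n,n+1])$. We conclude that
\[
r_{n+1}\le e^{-2}r_n+C\sqrt{\varepsilon_n+\varepsilon_{n+1}} .
\]
This is trivially true if $\varepsilon_n>1$ or $\varepsilon_{n+1}>1$. Since $(r_n)$ is bounded, iteration and the Cauchy--Schwarz inequality give $r_n^2\lesssim\sum_{l\le n}e^{-2(n-l)}\varepsilon_l$.

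It remains to see that $m_n\lesssim r_n^2+\varepsilon_n$. If the right side is smaller than an absolute constant, then \eqref{rbound} gives $d(U,\gamma_n)+|\theta|\lesssim r_n+\sqrt{\varepsilon_n}$ on $[\sigma_n,\sigma_{n+1}]$, and we apply \eqref{el3}. Otherwise we use Step 2. This proves \eqref{upper}. Together with \eqref{lower} it proves (ii).

\smallbreak\noindent\textbf{Step 4. Convergence.} We undo the scaling. For $L\ge10$, \eqref{lower} and \eqref{upper} give
\begin{equation}\label{tails}
\cB_\kappa(\Gamma;|x|>L)\lesssim\int_{|x|>L}k_\kappa,\qquad
\int_{|x|>2L}k_\kappa\lesssim\cB_\kappa(\Gamma;|x|>L)+e^{-L}\cB_\kappa(\Gamma).
\end{equation}
If $\kappa\ge2$, every interval admissible for $\cB_\kappa$ lies in some $J_n=x^{-1}([n-1,n+1])$. Testing with the minimizer for $\beta_1(J_n)$ and sorting $n$ modulo $3$, we find
\begin{equation}\label{scales}
\cB_\kappa(\Gamma;\Omega)\le3\bigl(\exp\cB_1(\Gamma;\Omega+[-2,2])-1\bigr).
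\end{equation}
So $\cK_\kappa$ is finite on $X^{-1}$.

If $\Gamma_n\to\Gamma$ locally, then $\int_Jk_\kappa$ converges for every compact $J$, by (C2). This gives lower semicontinuity. It also shows that, for $\Gamma\in X^{-1}$, $\cK_\kappa(\Gamma_n)\to\cK_\kappa(\Gamma)$ if and only if $\lim_L\limsup_n\int_{|x|>L}k_\kappa=0$.

For $\kappa=1$ this condition implies convergence in $X^{-1}$, by \eqref{tails}. Conversely, let $\Gamma_n\to\Gamma$ in $X^{-1}$. Then $\cB_1(\Gamma_n)$ is bounded, by the tail condition and by \eqref{lower} on bounded sets. So \eqref{tails} and \eqref{scales} give the condition for every $\kappa$. This proves (iii), and (iv) for $s=-1$.

For $s>-1$, all terms of $\cE^s$ are lower semicontinuous. So $\cE^s(\Gamma_n)\to\cE^s(\Gamma)$ if and only if every term converges and $\lim_K\limsup_n\sum_{\kappa>K}\kappa^{2s+2}\cK_\kappa(\Gamma_n)=0$. With (ii) this proves (iv). \qed

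\subsection{The space \texorpdfstring{$W$}{W}}
The functional
\[
\cD_K(\Gamma)=\int_{|x|<K}\delta_K+\sum_{\kappa>K}\int_{\kappa/4<|x|<\kappa}\delta_\kappa
\]
is lower semicontinuous under local convergence, by (C2). Note also that $\cF_K$ decreases in $K$ and that $\cF_1\le K^2\cF_K$.

\begin{lem}\label{lem:W}\
\begin{enumerate}[(a)]
\item $\cF_K+1/K\sim\cD_K+1/K$.
\item $\cF_K(\Gamma)\to0$ as $K\to\infty$, for every $\Gamma\in W$.
\item Let $\Gamma_n\to\Gamma$ locally, with $\Gamma_n,\Gamma\in W$. Then $\Gamma_n\to\Gamma$ in $W$ if and only if $\lim_L\limsup_n\cF_1(\Gamma_n;|x|>L)=0$. In this case $\limsup_n\cF_K(\Gamma_n)\le\cF_K(\Gamma)$ for every $K$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Lemma \ref{lem:pursuit} gives $\cD_K\lesssim\cF_K+1/K$. Conversely, choose any points $x_{\pm\kappa}\in\pm[0.9\kappa,\kappa)$. Let $\Omega_K=[x_{-K},x_K]$, and $\Omega_\kappa=[x_{-\kappa},x_{-\kappa/2})\cup(x_{\kappa/2},x_\kappa]$ for $\kappa>K$. Take $R=P_\kappa$ where $x\in\Omega_\kappa$. Its jumps are at most $\log2$ by \eqref{SP}, and $(\dot x^2+|\dot P_\kappa|^2/4\kappa^2)^{1/2}-\dot x=\delta_\kappa$. Thus
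\begin{equation}\label{Fupper}
\cF_K\lesssim\frac1K+\sum_{\kappa\ge K}\int_{x\in\Omega_\kappa}\delta_\kappa\le\frac1K+\cD_K .
\end{equation}

(b) Take $R$ of finite cost, and $L$ such that its cost on $|x|>L$ is small. Since $\inf_{P\in\HH}\ex(P)=0$ pointwise, we can replace $R$ on $|x|\le L$ by a Lipschitz curve with the same end points and with $\int\ex(R)$ small. Then let $K\to\infty$.

(c) The condition is necessary because $\cF_1(\,\cdot\,;|x|>K)\le2\cF_K$. Now assume it. Let $R$ be almost optimal for $\cF_K(\Gamma)$, let $L\gg K$, and let $R_n$ be almost optimal for $\cF_1(\Gamma_n;|x|>L/2)$. As a test curve for $\Gamma_n$ use $R$ on the fixed parameter interval $x^{-1}([-L,L])$ and $R_n$ outside it.

The cost inside converges to the cost for $\Gamma$. To estimate the two jumps, compare $R$ and $R_n$ with the points $P_L$ of $\Gamma$ and $\Gamma_n$, using Lemma \ref{lem:pursuit} and (C2). For large $n$ the jumps cost at most $C/L$ plus a multiple of the costs of $R$ and $R_n$ on $|x|>L/2$. Letting $n\to\infty$ and then $L\to\infty$ proves the last assertion. Convergence in $W$ follows from it and (b).
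\end{proof}

By (c), we can form diagonal sequences in $W$. That is, if $\Gamma_{n,l}\to\Gamma_n$ as $l\to\infty$ and $\Gamma_n\to\Gamma$, then $\Gamma_{n,l(n)}\to\Gamma$ whenever $l(n)$ grows fast enough. The same holds in $X^{-1}$, which is metrizable by Theorem \ref{thm:energies}(iv).

\subsection{Proof of Theorem \ref{thm:spaces}}
(i) Fix $r\in(-\frac12,s)$. On a bounded interval, multiplication maps $H^r\times H^{r+1}$ to $H^r$, and $q$ becomes small in $H^r$ after rescaling short subintervals. So \eqref{frame} is solved by contraction, and $q\mapsto G$ is Lipschitz from bounded sets of $H^r$ to $H^{r+1}\subset L^\infty$. This defines $\Gamma[q]$. Convergence in $d^s$ implies convergence in $H^s_\loc$ up to phases, and so local convergence of the filaments.

If $G^*G=\tilde G^*\tilde G$, then $\tilde GG^{-1}$ is diagonal and its derivative is off-diagonal. So it is constant, and $q,\tilde q$ differ by a phase. This is injectivity.

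Let $\chi\in C_c^\infty$ equal $1$ on $[-5,5]$. Put $v_n=\chi(\cdot-n)(q-c_n)$, with $|c_n|=1$ chosen to minimize $\|v_n\|_{H^s}$. Then $\|v_n\|_{H^s}^2$ is bounded by a multiple of the part $y\in[n,n+1]$ of the integral $d^s(1,q)^2$. Every admissible interval lies in one of the intervals $I_l=[\frac{l-2}\kappa,\frac{l+2}\kappa]$. On $I_l$ we compare $S$ with the spin field of the constant $c_n$, using the Lipschitz estimate for $\kappa^{-1}q(\cdot/\kappa)$. These rescaled potentials are locally bounded in $H^r$, uniformly in $\kappa$. We obtain
\[
\cB_\kappa(\Gamma[q];[n-2,n+2])\lesssim\kappa^{-1}\|\kappa^{-1}v_n(\cdot/\kappa)\|_{H^r}^2\sim\kappa^{-2}\int\la\xi/\kappa\ra^{2r}|\hat v_n|^2d\xi,
\]
with constants depending on $d^s(1,q)$. Since $\sum_\kappa\kappa^{2s}\la\xi/\kappa\ra^{2r}\lesssim\la\xi\ra^{2s}$, we have $\Gamma[q]\in X^s$. Along a convergent sequence of potentials the families $(v_n)_n$ are precompact in $\ell^2H^s$, which gives the two tail conditions.

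(iii) Let $V_l$ be the mean of $V$ over $I_l$. Take the geodesic $\gamma$ with $B=1$ whose frame is $e^{(x-l/\kappa)\sQ(1)}e^{\sQ(V_l)}G(l/\kappa)$. On $I_l$ we have $d(S,\gamma)\lesssim|V-V_l|+|V_l|/\kappa$, with a constant depending on $\|V\|_{L^\infty}$. So
\[
\cB_\kappa\lesssim\sup_{|h|\le4/\kappa}\|V(\cdot+h)-V\|_{L^2}^2+\kappa^{-2}\|V\|_{L^2}^2,
\]
and $E^s\lesssim\|V\|_{H^{s+1}}$.

(ii) The spaces $X^s$, $s<0$, are nested by definition, and $X^0$ embeds in them by (i). Let $\Gamma\in X^{-1}$, and let $\gamma_n$ be a minimizer for $\beta_1(J_n)$, where $J_n=x^{-1}([n-1,n+1])$. For $|x|>L$ we take for $R$ the unit vector in the direction of $\sum_n(1-|x-n|)_+\gamma_n(x)$. This sum has length at least one. If $\cB_1(\Gamma;|x|>L-2)\le1$, consecutive geodesics are at bounded distance, so $|\dot R|\lesssim\dot x$ and
\[
\cF_1(\Gamma;|x|>L)\lesssim\cB_1(\Gamma;|x|>L-2)+1/L .
\]
By Lemma \ref{lem:W}(c), $X^{-1}\subset W$ continuously.

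For density in $X^{-1}$, note that $\beta_1(J_n)\to0$ as $|n|\to\infty$. By \eqref{el3} we may change the speed of $\gamma_n$ to $2$ and keep $\int_{J_n}\ex(\gamma_n)\to0$. Cut $\Gamma$ at the right end of $J_n$ and continue it with the spin field $\gamma_n$. Do the same on the left with $J_{-n}$. Intervals beyond the cuts contribute nothing to $\cB_1$, and an interval containing a cut contributes $o(1)$. So these filaments converge to $\Gamma$ in $X^{-1}$.

Next approximate $\dot\Gamma_\perp$ almost everywhere by smooth functions of modulus less than one, changing it only on a fixed compact set. This gives smooth potentials which are constants of modulus one near $\pm\infty$. They lie in $X^0$, in which $1+C_c^\infty$ is dense \cite{KL2}.

For density in $W$, take $R$ of finite cost. Cut $\Gamma$ at $x=\pm n$ and continue it by straight rays in the directions of $R$ at the cuts. These filaments converge to $\Gamma$ by Lemma \ref{lem:W}(c). The same smoothing then gives potentials in $C_c^\infty$. \qed

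\section{The propagator of the Lax pair}\label{sec:flow}

\subsection{Links and uniqueness}
We call a function $\phi$ on $\C_+$ \emph{negligible} if its integral for area measure satisfies $\int_{|\lambda|<r}|\phi|=o(r^3)$ as $r\to\infty$. By \eqref{SP}, $\log p$ is negligible. If $\Xi$ is entire and $\log^+\|\Xi\|$ is negligible in both half planes, then $\Xi$ has exponential type zero, by subharmonicity. If such a function is bounded on the imaginary axis, it is constant, by the Phragm\'en--Lindel\"of theorem.

A \emph{link} from $(\Gamma^0,\sigma^0)$ to $(\Gamma^1,\sigma^1)$ is an entire matrix function $\Psi$, with values in $SU(1,1)$ on $\R$, such that $\Psi\cL^0_\pm(\sigma^0,\lambda)=\cL^1_\pm(\sigma^1,\lambda)$. Its \emph{gain} is
\[
\varphi(\lambda)=\log\frac{|\Psi(\lambda)\psi|}{|\psi|},\qquad0\ne\psi\in\cL^0_-(\sigma^0,\lambda),\quad\lambda\in\C_+ .
\]
Gains add under composition and change sign under inversion. The transfer matrix across $J=[\sigma,\sigma']$ is a link. By \eqref{pursuit} and (C4) its gain satisfies
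\begin{equation}\label{transfer}
-\tfrac12\log p(\sigma,\lambda)\le\varphi(\lambda)-\tau(J)\Im\lambda\le\varepsilon|\lambda|+C_\varepsilon .
\end{equation}

\begin{defi}\label{def:arrow}
We write $\Gamma^0\to_t\Gamma^1$ if there is a link for which
\[
\varphi(\lambda)-\Im\bigl(2t\lambda^2+(x^1(\sigma^1)-x^0(\sigma^0))\lambda\bigr)
\]
is negligible.
\end{defi}

By \eqref{transfer} this does not depend on $\sigma^0$ and $\sigma^1$. It does not depend on the representatives either. If $\Gamma^0\to_t\Gamma^1$ and $\Gamma^1\to_{t'}\Gamma^2$, then $\Gamma^1\to_{-t}\Gamma^0$ and $\Gamma^0\to_{t+t'}\Gamma^2$.

Let $\Pi_\pm$ be the projection onto $\cL_\pm$ along $\cL_\mp$. Then $\|\Pi_\pm\|\lesssim|1-w\tilde w|^{-1}\lesssim p$. The adjugate of $\Psi\Pi^0_+=\Pi^1_+\Psi$ is $\Psi^{-1}\Pi^1_-$. Hence every link satisfies
\begin{equation}\label{linkbounds}
e^\varphi\le\|\Psi\Pi^0_-\|\lesssim p^0e^\varphi,\qquad\|\Psi\Pi^0_+\|\lesssim p^1e^{-\varphi}.
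\end{equation}
The matrices $\Psi$ and $\Pi_\pm$ have the symmetry $F(\bar\lambda)=\sQ(1)\overline{F(\lambda)}\sQ(1)$. So these bounds extend to the lower half plane by reflection.

\begin{lem}[Splitting]\label{lem:split}
For every link there is a matrix valued measure $\nu$ on $\R$ such that, for all $\kappa>0$,
\[
\int\frac{\kappa\,d|\nu|(\xi)}{\xi^2+\kappa^2}\lesssim\sqrt{p^0(i\kappa)p^1(i\kappa)},
\]
and $\Psi\Pi^0_--\cC$ and $\Psi\Pi^0_++\cC$ extend to entire functions, where
\[
\cC(\lambda)=\int\Bigl(\frac1{\xi-\lambda}-\frac\xi{\xi^2+\kappa^2}\Bigr)d\nu(\xi).
\]
\end{lem}

\begin{proof}
Let $M=i(\Pi_--\frac12)\sj$. Then $M(\bar\lambda)=M(\lambda)^*$, and on $\C_+$ a computation gives
\[
M=\frac i2(1+\Theta)(1-\Theta)^{-1},\qquad\Theta=\begin{pmatrix}0&\tilde w\\w&0\end{pmatrix}.
\]
Since $\|\Theta\|<1$, $M$ is a matrix Herglotz function. Its measure $\varrho$ satisfies $\int\kappa(\xi^2+\kappa^2)^{-1}d\operatorname{tr}\varrho\lesssim p(i\kappa)$.

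From $\Pi^1_-=\Psi\Pi^0_-\Psi^{-1}$ and $\Psi(\lambda)^{-1}=\sj\Psi(\bar\lambda)^*\sj$ we get $M^1(\lambda)=\Psi(\lambda)M^0(\lambda)\Psi(\bar\lambda)^*$. Multiplying the Cauchy integral of a compactly supported measure by an entire function is the same, up to an entire function, as multiplying the measure by it. Localizing, we conclude that $\varrho^1=\Psi\varrho^0\Psi^*$, and that $\Psi\Pi^0_--\cC$ is entire for $\nu=-i\Psi\varrho^0\sj$. The claim for $\Pi^0_+$ follows from $\Pi_++\Pi_-=1$.

Finally $\|\Psi\mathsf m\|^2\le\|\Psi\mathsf m\Psi^*\|\,\|\mathsf m\|$ for every matrix $\mathsf m\ge0$. We apply this to the density of $\varrho^0$ with respect to its trace, and use the Cauchy--Schwarz inequality.
\end{proof}

\begin{prop}[Uniqueness]\label{prop:rigid}
For every filament $\Gamma$ and every $t$ there is at most one filament $\Gamma'$ with $\Gamma\to_t\Gamma'$.
\end{prop}

\begin{proof}
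It suffices to show that $\Gamma^0\to_0\Gamma^1$ implies $\Gamma^0=\Gamma^1$.

We first choose base points. By \eqref{pursuit}, $p=p^0(\cdot,i\kappa)$ satisfies $\dot p\le2\kappa(1-p\dot x)$. With \eqref{SP} this bounds $\int_Jp\,\dot x$ uniformly in $\kappa\ge1$. By Fatou's lemma, $\liminf_{\kappa\to\infty}p^0(\sigma,i\kappa)<\infty$ for $\dot x\,d\sigma$-almost every $\sigma$. Only countably many level sets of $x^0$ or $x^1$ are nontrivial. So we can choose such a point $\sigma^0$, and $\sigma^1$ with $x^1(\sigma^1)=x^0(\sigma^0)$, so that $x^1$ takes this value only at $\sigma^1$.

The link $\Psi$ for these points has negligible gain. By \eqref{linkbounds} it has exponential type zero.

For $\sigma<\sigma^1$ let $\Psi_\sigma$ be $\Psi$ followed by the transfer matrix from $\sigma^1$ to $\sigma$. Put $\tau=x^1(\sigma^1)-x^1(\sigma)>0$. By \eqref{transfer} and \eqref{linkbounds},
\[
\|\Psi_\sigma\Pi^0_-\|\lesssim p^0\sqrt{p^1(\sigma)}\,\|\Psi\|\,e^{-\tau\Im\lambda}\qquad\text{on }\C_+ .
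\]
Apply Lemma \ref{lem:split} to $\Psi_\sigma$. We have $\|\cC\|\lesssim(1+|\lambda|^2)/|\Im\lambda|$, and $\cC=o(|\lambda|)$ along the imaginary axis. So the entire function $\Xi=\Psi_\sigma\Pi^0_--\cC$ has type zero and is $o(|\lambda|)$ along the imaginary axis. Then $(\Xi(\lambda)-\Xi(0))/\lambda$ vanishes, that is, $\Xi$ is constant. Differentiating,
\[
\|\partial_\lambda(\Psi_\sigma\Pi^0_-)(i\kappa)\|=\|\cC'(i\kappa)\|\lesssim\kappa^{-1}\sqrt{p^0(\sigma^0,i\kappa)\,p^1(\sigma,i\kappa)},
\]
with an absolute constant. Let $\sigma\uparrow\sigma^1$. The same argument with $\sigma\downarrow\sigma^1$ applies to $\Pi^0_+$. Adding the two estimates gives
\[
\|\Psi'(\pm i\kappa)\|\lesssim\kappa^{-1}\sqrt{p^0(\sigma^0,i\kappa)\,p^1(\sigma^1,i\kappa)} .
\]

By \eqref{SP} the right side is bounded for $\kappa\ge1$, so $\Psi'$ is constant. By the choice of $\sigma^0$ it tends to zero along a sequence. Thus $\Psi$ is a constant element of $SU(1,1)$. After changing the representative of $\Gamma^1$ the Weyl lines coincide, and (C3) gives $\Gamma^0=\Gamma^1$.
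\end{proof}

\subsection{Finite speed of propagation}
In this subsection and the next, $q$ is a solution of \eqref{GP} with values in $\cS$. Let $u(t,x,\lambda)$, $\Im\lambda\ge0$, be its Jost solution, asymptotic to $e^{-i\lambda x}(1,0)^T$ as $x\to-\infty$. The function $e^{i\lambda x}u_1$ is continuous, holomorphic for $\lambda\in\C_+$, and bounded by $\exp\|q(t)\|_{L^1}$. Moreover $e^{it-2i\lambda^2t}u$ solves both equations in \eqref{Lax}, and the analogous statement holds at $+\infty$ \cite{FT}. By \eqref{pursuit}, $|e^{i\lambda x}u_1|\ge1$. So
\[
\mu(t,x)=\log|e^{i\lambda x}u_1(t,x,\lambda)|
\]
is a bounded harmonic function of $\lambda$, which we identify with its boundary values. On $\R$ it measures the spectral mass to the left of $x$.

At a given point $(t,x)$ we use the representative with $G=1$ there. Then $w=u_2/u_1$ and $p(i\kappa)=1+\delta_\kappa$. The propagator of \eqref{Lax} from $(t',x')$ to $(t'',x'')$ is a link. At $\lambda=\xi+i\eta$ its gain is
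\begin{equation}\label{gain}
\varphi=\bigl(4(t''-t')\xi+x''-x'\bigr)\eta+\mu(t'',x'')-\mu(t',x')+O(1).
\end{equation}
The distance $d=d(P_\kappa,S)$ vanishes at $-\infty$ and satisfies $d_x\le2|q|-2\kappa\sinh d$. So
\begin{equation}\label{Linfty}
\delta_\kappa\le\kappa^{-2}\|q(t)\|_{L^\infty}^2 .
\end{equation}

We use the norms
\[
\|f\|_\kappa=\int_\R\frac{|f(\xi)|}{\max(|\xi|,\kappa)^2}\,d\xi .
\]
For $|\lambda|\lesssim\kappa$ the Poisson integral of $f$ is $O(\kappa^2\|f\|_\kappa/\eta)$, and its $L^1$ norm over this region is $O(\kappa^3\|f\|_\kappa)$. We write $f_+$ and $f_-$ for the positive and negative parts of $f$.

\begin{lem}\label{lem:increment}
Fix $t$, let $x<x'$ and $g=\mu(t,x')-\mu(t,x)$. Then
\[
\frac1\pi\int\frac{g\,d\xi}{\xi^2+\kappa^2}=\int_x^{x'}\delta_\kappa+\frac1{2\kappa}\log\frac{2+\delta_\kappa(x')}{2+\delta_\kappa(x)},\qquad
\|g_-\|_\kappa\lesssim\frac{\log(2+\delta_\kappa(x))}\kappa .
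\]
In particular $\|g\|_\kappa$ and $\int_x^{x'}\delta_\kappa$ are comparable, up to an additive error of size $O(\kappa^{-1}\log(2+\delta_\kappa(x)+\delta_\kappa(x')))$.
\end{lem}

\begin{proof}
The left side of the identity is $g(i\kappa)/\kappa$. So it follows from \eqref{pursuit} and $|u_1|^2=\frac12(2+\delta_\kappa)[u]$.

Let $(a,b)$ be the first row of the transfer matrix of \eqref{Lax} from $x$ to $x'$, multiplied by $e^{i\lambda(x'-x)}$. Every solution satisfies $[u]_x\ge2\eta[u]$. Hence $|a+b\zeta|^2\ge1-|\zeta|^2$ for $|\zeta|<1$, so that $|a|\ge1$ and $|b|\le|a|$. Therefore
\[
g=\log|a+bw|\ge-h,\qquad h=\log2-\log|1+wb/a|,
\]
with $w$ evaluated at $x$. The function $h$ is positive and harmonic, and $h(i\kappa)\lesssim\log(2+\delta_\kappa(x))$. This bounds $g_-$.
\end{proof}

\begin{lem}[Finite speed]\label{lem:speed}
Let $0<\varepsilon<1$ and $\kappa\ge\kappa_0(\varepsilon)$. Let $f=\mu(t'',x'')-\mu(t',x')$, where $\delta_\kappa\le\kappa^2$ at both points and $\|f_+\|_\kappa\le\kappa^{1/2}$. Let $I\subset[-\kappa/\varepsilon,\kappa/\varepsilon]$ be an interval such that
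\[
4(t''-t')\xi+x''-x'\le-\varepsilon\kappa\qquad\text{whenever }\dist(\xi,I)\le\varepsilon\kappa .
\]
Then $\int_If_+\,d\xi\le C_\varepsilon\kappa\log\kappa$.
\end{lem}

\begin{proof}
Constants may depend on $\varepsilon$. Apply Lemma \ref{lem:split} to the propagator $\Psi$ and put $\Xi=\Psi\Pi^0_--\cC$. Let $h$ be the Poisson integral of $f_+$, extended evenly in $\eta$. Consider the region $\dist(\xi,I)\le\varepsilon\kappa$, $|\eta|\le\kappa$. There $p^0$ and $\|\cC\|$ are $O(\kappa^3/|\eta|)$. So \eqref{linkbounds} and \eqref{gain} give
\[
\log^+\|\Xi\|\le(h-\varepsilon\kappa|\eta|)_++C\log(\kappa^4/|\eta|).
\]
Moreover $h\lesssim\kappa^{5/2}/|\eta|$, and the integral of $h$ over the region is $O(\kappa^{7/2})$.

Now take the thin rectangle $\dist(\xi,I)\le\varepsilon\kappa/2$, $|\eta|\le\kappa^{4/5}$. The function $\log^+\|\Xi\|$ is subharmonic. By the mean value inequality it is $O(\kappa^{3/2})$ on the whole rectangle. On the horizontal sides $h\le\varepsilon\kappa|\eta|$, so there it is $O(\log\kappa)$. Seen from $I$, the vertical sides have harmonic measure $O(e^{-c\kappa^{1/5}})$. Hence $\log^+\|\Xi\|\lesssim\log\kappa$ on $I$.

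By \eqref{linkbounds}, $e^f\lesssim\|\Xi\|+\|\cC(\cdot+i0)\|$ almost everywhere on $I$. Each entry of $\cC$ is a combination of four Herglotz functions $F$ with $|F(i\kappa)|\lesssim\kappa^2$. As $\log|F+i|$ is positive and harmonic, $\int_I\log|F+i|\,d\xi\lesssim\kappa\log\kappa$. This proves the lemma.
\end{proof}

\subsection{The a priori estimate}

\begin{prop}\label{prop:apriori}
Let $|t|\le\frac1{20}$ and $\varepsilon_K=\cF_K(q(0))+\frac{\log K}K$. There are $K_0$, depending only on an upper bound for $\cF_1(q(0))$, and points $x_*,x_*'\in[0,K_0]$, with the following properties. We have $\delta_{K_0}\le1$ at $(0,x_*)$ and at $(t,x_*')$, and $f=\mu(t,x_*')-\mu(0,x_*)$ satisfies, for $K\ge K_0$,
\begin{gather}
\cF_K(q(t))+\|f\|_K\lesssim\varepsilon_K,\label{apriori}\\
\|f_+\|_K\lesssim\frac{\log K}K+\int_0^{2K}\delta_{2K}(0,x)\,dx+\sum_{\kappa\ge K}\int_\kappa^{4\kappa}\delta_{4\kappa}(0,x)\,dx .\label{oneside}
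\end{gather}
The implicit constants are absolute.
\end{prop}

\begin{proof}
By Lemma \ref{lem:W}(a), $\cD_\kappa(q(0))\lesssim\varepsilon_K$ for $\kappa\ge K$. Call a point of $\pm[0.9\kappa,\kappa)$ \emph{good} if $\delta_\kappa\le1$ there. At a good point $\delta_{\kappa'}\lesssim\kappa/\kappa'+\kappa'/\kappa$, by \eqref{SP}. If $K_0$ is large, there are good points $x_{\pm\kappa}$ at time $0$ for all dyadic $\kappa\ge K_0$.

\smallbreak\noindent\textbf{Step 1. Downward induction.} We claim that for dyadic $\kappa\ge K_0$ there are good points $x'_{\pm\kappa}$ at time $t$ such that
\[
F_\kappa=\bigl(\mu(t,x'_\kappa)-\mu(0,x_{2\kappa})\bigr)_+,\qquad
F_{-\kappa}=\bigl(\mu(0,x_{-2\kappa})-\mu(t,x'_{-\kappa})\bigr)_+
\]
satisfy
\begin{equation}\label{ind}
\int_{|\xi|\le\kappa}F_{\pm\kappa}\,d\xi\lesssim\kappa\log\kappa .
\end{equation}
The geometric hypothesis of Lemma \ref{lem:speed} holds here with $I=[-\kappa,\kappa]$ and $\varepsilon=\frac12$. So it suffices to find good points with $\|F_{\pm\kappa}\|_\kappa\le\kappa^{1/2}$. For $\kappa$ large, depending on the solution, this follows from \eqref{Linfty} and the boundedness of $\mu$. In fact $\|F_{\pm\kappa}\|_\kappa\to0$.

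Assume the claim at all dyadic scales $\rho\ge2\kappa$. For these scales
\[
F_\rho\le F_{2\rho}+\bigl(\mu(t,x'_{2\rho})-\mu(t,x'_\rho)\bigr)_-+|\mu(0,x_{4\rho})-\mu(0,x_{2\rho})| .
\]
The weights in $\|\cdot\|_\rho$ and $\|\cdot\|_{2\rho}$ agree for $|\xi|\ge2\rho$. So \eqref{ind} at the scale $2\rho$ and Lemma \ref{lem:increment} give
\begin{equation}\label{rec}
\|F_\rho\|_\rho\le\|F_{2\rho}\|_{2\rho}+C\frac{\log\rho}\rho+C\int_\rho^{4\rho}\delta_{4\rho}(0,x)\,dx .
\end{equation}
The same holds on the left. Summing, we get $\|F_{\pm2\kappa}\|_{2\kappa}\lesssim\varepsilon_\kappa$.

Put $g_\rho=\mu(0,x_\rho)-\mu(0,x_{-\rho})$ and $g'_\rho=\mu(t,x'_\rho)-\mu(t,x'_{-\rho})$. Then
\begin{equation}\label{gg}
g'_\rho\le g_{2\rho}+F_\rho+F_{-\rho}.
\end{equation}
With $\rho=2\kappa$, Lemma \ref{lem:increment} yields $\int_{-\kappa}^\kappa\delta_\kappa(t,x)\,dx\lesssim\varepsilon_\kappa$. If $K_0$ is large, this integral is less than $\kappa/10$, so good points $x'_{\pm\kappa}$ exist. Now \eqref{rec} holds for $\rho=\kappa$ as well. Thus $\|F_{\pm\kappa}\|_\kappa\lesssim\varepsilon_\kappa$, and this is at most $\kappa^{1/2}$ for large $K_0$. The induction is complete.

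\smallbreak\noindent\textbf{Step 2. The bounds for $f$.} Take $x_*=x_{K_0}$ and $x_*'=x'_{K_0}$. Then
\begin{align*}
f&\le\bigl(\mu(t,x'_K)-\mu(t,x_*')\bigr)_-+F_K+|\mu(0,x_{2K})-\mu(0,x_*)|,\\
-f&\le\bigl(\mu(t,x_*')-\mu(t,x'_{-K})\bigr)_-+F_{-K}+|\mu(0,x_*)-\mu(0,x_{-2K})| .
\end{align*}
Lemma \ref{lem:increment} and \eqref{rec} give \eqref{oneside} and $\|f\|_K\lesssim\varepsilon_K$.

\smallbreak\noindent\textbf{Step 3. The bound for $\cF_K$.} Let $\Delta_K=g_K$ and $\Delta_\kappa=g_\kappa-g_{\kappa/2}$ for $\kappa>K$. Define $\Delta'_\kappa$ in the same way from $g'$. By Lemma \ref{lem:increment},
\[
\sum_{\kappa\ge K}\|\Delta_\kappa\|_\kappa\lesssim\varepsilon_K,\qquad\|(\Delta'_\kappa)_-\|_\kappa\lesssim1/\kappa .
\]
The dyadic sum $\sum_{\rho\ge\kappa}\rho^{-2}\mathbf 1_{|\xi|\le\rho}$ is comparable to $\max(|\xi|,\kappa)^{-2}$. Using this twice, together with \eqref{gg} and \eqref{ind}, we obtain
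\begin{align*}
\sum_{\kappa\ge K}\|\Delta'_\kappa\|_\kappa
&\le\frac CK+C\sum_{\rho\ge K}\rho^{-2}\int_{|\xi|\le\rho}g'_\rho\,d\xi\\
&\lesssim\frac{\log K}K+\sum_{\rho\ge K}\rho^{-2}\int_{|\xi|\le\rho}|g_{2\rho}|\,d\xi\lesssim\varepsilon_K .
\end{align*}
Lemma \ref{lem:increment} and \eqref{Fupper}, with the points $x'_{\pm\kappa}$, give $\cF_K(q(t))\lesssim\varepsilon_K$.
\end{proof}

\begin{lem}[Limits]\label{lem:limit}
Let $q_n$ be Schwartz solutions with $\cF_1(q_n(0))$ bounded, and let $t_n\to t$ with $|t_n|\le\frac1{20}$. Suppose that $q_n(0)\to\Gamma^0$ and $q_n(t_n)\to\Gamma^1$ locally. Let $f_n$ be given by Proposition \ref{prop:apriori}. Along a subsequence, the measures $f_n\,d\xi/(\pi(1+\xi^2))$ converge weakly on $\R\cup\{\infty\}$. If $a\in\R$ is the mass of the limit at $\infty$, then
\[
\Gamma^0\to_t(\Gamma^1,x^1+a).
\]
\end{lem}

\begin{proof}
The measures are bounded by \eqref{apriori}. The Poisson integrals of $f_n$ are bounded in $L^1$ on bounded subsets of $\C_+$. Along the subsequence they converge pointwise to the sum of $a\Im\lambda$ and the Poisson integral of a measure on $\R$. The latter is negligible, by dominated convergence.

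Take converging representatives of the filaments. The parameters of the points $x_*,x_*'\in[0,K_0]$ are bounded, so we may assume that they converge. By (C2) the values of $P_{K_0}$ at these points converge. Since $\delta_{K_0}\le1$ there, the spins and hence the frames $G$ at these points are bounded.

So the propagators $\Psi_n$, written in these representatives, still have the gain \eqref{gain}, with a uniform $O(1)$. By \eqref{linkbounds} and \eqref{SP} the nonnegative subharmonic functions $\log\|\Psi_n\|$ are bounded in $L^1_\loc(\C)$. Thus a subsequence of $\Psi_n$ converges locally uniformly. By (C2) the limit is a link, and its gain is the limit of the gains.
\end{proof}

\subsection{Proof of Theorem \ref{thm:W}}
Let $\Gamma\in W$. Let $q_n$ be Schwartz solutions with $q_n(0)\to\Gamma$ in $W$, and let $t_n\to t$, $|t_n|\le\frac1{20}$. Put $\Gamma_n=\Gamma[q_n(t_n)]$. By Lemma \ref{lem:W} and Proposition \ref{prop:apriori},
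\begin{equation}\label{eq:equi}
\limsup_n\bigl(\cD_K(\Gamma_n)+\|f_n\|_K\bigr)\lesssim\cF_K(\Gamma)+\frac{\log K}K\qquad(K\ge K_0),
\end{equation}
and the right side tends to zero as $K\to\infty$.

\smallbreak\noindent\textbf{Step 1. Compactness.} Normalize $\Gamma_n(0)=0$, $x_n(0)=0$ and $P_1(0)=o$. For fixed $K\ge K_0$ the integrals $\int_{|x_n|<K}\ell_K$ are bounded. So $P_K$ stays in a bounded set on $\{|x_n|<K\}$, and by \eqref{el1} these parameter intervals have bounded length. By the Arzel\`a--Ascoli theorem a subsequence of $(\Gamma_n,x_n)$ converges locally uniformly to some $(\Gamma',\tilde x)$, where $\tilde x$ maps $\R$ onto $\R$.

Weak limits of unit vectors have length at most one, so $\dot{\tilde x}\le|\dot\Gamma'|$. In particular $\Gamma'$, with its own proper time, is a filament. By (C2), for compact $J$ and large $K$,
\[
\int_J|\dot\Gamma'|-\dot{\tilde x}\le\int_J\la P_K,\dot\Gamma'\ra-\dot{\tilde x}\le\limsup_n\cD_K(\Gamma_n).
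\]
By \eqref{eq:equi}, $\tilde x$ is the proper time of $\Gamma'$. So $\Gamma_n\to\Gamma'$ locally along the subsequence.

\smallbreak\noindent\textbf{Step 2. The flow.} By \eqref{eq:equi} we have $a=0$ in Lemma \ref{lem:limit}, so $\Gamma\to_t\Gamma'$. By Proposition \ref{prop:rigid}, $\Gamma'$ depends only on $\Gamma$ and $t$. We call it $\Phi_t\Gamma$. The whole sequence $\Gamma_n$ converges to it locally. Lower semicontinuity of $\cD_K$ and Lemma \ref{lem:W}(a) give \eqref{Wbound}, and so $\Phi_t\Gamma\in W$.

By composition, for every $t\in\R$ there is a unique $\Phi_t\Gamma$ with $\Gamma\to_t\Phi_t\Gamma$, and it lies in $W$. Uniqueness gives the group law. Constant sequences $q_n$ show that $\Phi$ extends the flow on $\cS$.

\smallbreak\noindent\textbf{Step 3. Continuity.} Let $\Gamma^n\to\Gamma$ in $W$ and $t_n\to t$, $|t_n|\le\frac1{20}$. By a diagonal choice there are Schwartz solutions $q_n$ with $q_n(0)\to\Gamma$ in $W$, such that the local distance between $q_n(t_n)$ and $\Phi_{t_n}\Gamma^n$ tends to zero. Hence $\Phi_{t_n}\Gamma^n\to\Phi_t\Gamma$ locally. By \eqref{Wbound} the convergence holds in $W$. The group law extends this to all times. The extension is unique because $C_c^\infty$ is dense.

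\smallbreak\noindent\textbf{Step 4. Data in $X^0$.} Let $q$ be a solution in $1+\cS$. Its Jost solution $u(t,0,\lambda)$ is continuous and nonzero on $\Im\lambda\ge0$, and tends to $(1,0)^T$ as $\lambda\to\infty$ \cite{FT,CJ}. Moreover $e^{-2iz\lambda t}u$ solves \eqref{Lax}, and the analogous statement holds at $+\infty$. So the propagator from $(0,0)$ to $(t,0)$ is a link with gain
\[
2t\Im(\lambda z)+O(1)=\Im(2t\lambda^2)+O(1).
\]
Thus $q(t)=\Phi_tq(0)$. By density and continuity this extends to $X^0$. \qed

\subsection{Proof of Theorem \ref{thm:sharp}}
We have $\|\partial_x^jV_N\|_{L^2}\sim N^j$ for $j=0,1,2$, and the convergence of $q_N-q$ is immediate. For large $N$, $q=1$ near $[-2L,-L]$. So the frame of $q_N$ is $e^{\sQ(V_N)}G$, and $d(S_N,S)=2|V_N|$. Testing with the geodesic $S$ on intervals which meet $[-2L,-L]$ shows that $\cB_1(q_N)$ is bounded.

Suppose that $S_N(t)\to S(t)$ in distributions along a subsequence. Since $S(t)$ is smooth, the nonnegative functions $\la S_N(t),S(t)\ra-1$ tend to zero in $L^1_\loc$. By \eqref{el2}, $S_N(t)\to S(t)$ in $L^1_\loc$, so the filaments converge locally.

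Multiply $q_N$ by a real cutoff which equals one on a very long interval. By Lemma \ref{lem:W}(c) and Theorem \ref{thm:W}, the solutions with these compactly supported data still converge locally to $q(t)$ at time $t$, if the intervals grow fast enough. From now on $q_N$ denotes these solutions. The numbers $\cF_1(q_N(0))$ are bounded, as we see by taking for $R$ the spin field of the truncation of $q$.

Let $f_N$ and $a$ be as in Lemma \ref{lem:limit}. By Proposition \ref{prop:rigid}, $q(t)$ agrees with its translate by $a$ up to a phase. Since $0\ne q_x(t)\in L^2$, this forces $a=0$. We shall show that $a<0$.

The data are uniformly bounded for $x\ge-L-1$. So \eqref{oneside} and Lemma \ref{lem:pursuit}, with $R=S_N$, give
\begin{equation}\label{pospart}
\|(f_N)_+\|_K\lesssim\frac{\log K}K .
\end{equation}
It therefore suffices to find $\varepsilon,c>0$ such that
\begin{equation}\label{goal}
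\int_If_N\,d\xi\le-cN^2\qquad\text{for }I=[-N/\varepsilon,-\varepsilon N]\text{ and large }N.
\end{equation}
Indeed, \eqref{goal} shows that a fixed amount of negative mass escapes to $\infty$, and by \eqref{pospart} no positive mass does.

Let $g=\mu(0,-L)-\mu(0,-2L)$. This function is even, because the datum is real for $x\le-L$. By \eqref{Linfty}, $\delta_\kappa=o(1)$ uniformly at time $0$ when $\kappa\ge\varepsilon N$. Apply Lemma \ref{lem:increment}, and Lemma \ref{lem:pursuit} with $R=S$ and with $R=S_N$. For large $N$ this gives
\[
\|g\|_{\varepsilon N}\lesssim1,\qquad\|g\|_{N/\varepsilon}\lesssim\varepsilon^2,\qquad\|g_-\|_N=o(1),
\]
with constants independent of $\varepsilon$.

We also need a lower bound. On $[-2L,-L]$ the function $w(\cdot,iN)=\tanh(r/2)$ is real. Here $\delta_N=\cosh r-1$ and $r_x=2q_N-2N\sinh r$. Multiplying by $\partial_xV_N$ and integrating by parts gives
\[
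N^2\lesssim\|\partial_xV_N\|_{L^2}^2\lesssim N^2\|r\|_{L^2(-2L,-L)} .
\]
So $\|g\|_N\gtrsim1$ by Lemma \ref{lem:increment}. The regions $|\xi|<\varepsilon N$ and $|\xi|>N/\varepsilon$ contribute $O(\varepsilon^2)$ to $\|g\|_N$. We fix $\varepsilon$ small. Since $g$ is even, it follows that $\int_Ig\,d\xi\gtrsim N^2$.

Finally let $\tilde g=\mu(0,x_*)-\mu(0,-L)$. Lemmas \ref{lem:increment} and \ref{lem:pursuit} give $\|\tilde g\|_N=o(1)$. We apply Lemma \ref{lem:speed}, at the scale $N$ and with $t\varepsilon$ in place of $\varepsilon$, to
\[
\mu(t,x_*')-\mu(0,-2L)=f_N+g+\tilde g .
\]
Its hypotheses hold, because $\|f_N+g+\tilde g\|_N$ is bounded, $\delta_N\lesssim N$ at both points, and $x_*'+2L=o(N)$. Hence $\int_I(f_N+g+\tilde g)\,d\xi\le CN\log N$. This proves \eqref{goal}, and so $a<0$, a contradiction. \qed

\end{document}
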